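\documentclass[12pt,leqno]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^{3}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\db}{\bar\partial}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\stmt}[1]{\medskip\noindent\textbf{\underline{#1.}}\ }

\title{The Nahm Transform for Hyperbolic Monopoles\\ of Arbitrary Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every SU(2) monopole on $\mathbb{R}^3$ can be constructed from a solution of Nahm's equations. On hyperbolic space $\HH$ such a construction has been known only for integral mass, where it is given by the difference equations of Braam and Austin. We find a system of ordinary differential equations for four $k\times k$ matrices whose solutions on an interval of length $m+1$, subject to two rank conditions, correspond bijectively to the monopoles on $\HH$ of charge $k$ and mass $m$, for every real $m>0$. The monopole is recovered by solving a linear ordinary differential equation. We also characterize the spectral curves of smooth monopoles of any mass, proving the hyperbolic analogue of Hitchin's theorem. The main step is an identity which expresses the $L^2$ pairing of solutions of the linear equation as a boundary term.
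\end{abstract}

\section{Mass and the Nahm Transform}

The Nahm transform [N, H2] replaces a monopole on $\mathbb{R}^3$ by a matrix valued solution of an ordinary differential equation. The charge becomes the size of the matrices and the mass becomes the length of the interval. On $\HH$ the mass $m$ cannot be scaled away, and the theory has so far divided into two cases. If $m$ is an integer, the monopole is a circle invariant instanton on $S^4$ [A], and the ADHM construction turns it into a solution of a difference equation on a lattice with $m$ sites [BA]. For the remaining masses there are still monopoles of every charge, as L.~M.~Sibner and R.~J.~Sibner showed by gluing [SS], but there is no smooth instanton on $S^4$ and no such lattice. We show that a single differential equation governs all masses.

A \emph{monopole} will mean a smooth SU(2) connection $A$ and Higgs field $\Phi$ on $\HH$, of curvature $-1$, such that
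\begin{equation}\tag{1.1}
d_A\Phi=*F_A,\qquad \int_{\HH}|F_A|^2\,dV<\infty,\qquad \lim_{x\to\infty}|\Phi(x)|=m>0 .
\end{equation}
Here $|\Phi|^2=-2\operatorname{tr}\Phi^2$, so the \emph{mass} $m$ is that of [SS] and twice that of [MS1, NR]. The \emph{charge} $k$ is the absolute value of the degree of an eigenbundle of $\Phi$ on a large sphere. Throughout,
\[
\mu=m/2,\qquad T=(m+1)/2,\qquad I=(-T,T).
\]

Let $X_0,\dots,X_3$ be Hermitian $k\times k$ matrices such that $X(n)=X_0+\sum n_jX_j$ is invertible for all $n\in S^2$. Writing $\av{\,\cdot\,}$ for the average over the sphere, put
\[
G_0=\av{X(n)^{-1}},\qquad G_j=\av{n_jX(n)^{-1}}\quad (j=1,2,3).
\]
We call the following system the \emph{hyperbolic Nahm equations}:
\begin{equation}\tag{1.2}
\begin{aligned}
X_1'&=-i\,(X_2G_0X_3-X_3G_0X_2)\quad\text{and cyclically},\\
X_0'&=-i\sum_{\rm cyclic}(X_2G_1X_3-X_3G_1X_2).
\end{aligned}
\end{equation}
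With the Pauli matrices $\sigma_j$, form the $2k\times 2k$ matrices
\[
\vec X=\sum\sigma_j\otimes X_j,\qquad \X=1\otimes X_0+\vec X,\qquad \check\X=1\otimes X_0-\vec X .
\]
\emph{Nahm data} of charge $k$ and mass $m$ are a solution of (1.2) on $I$, with $X(n)$ positive definite for all $n$ and $t$, such that
\begin{equation}\tag{1.3}
\operatorname{rank}\X(T-1)=\operatorname{rank}\check\X(1-T)=k+1 .
\end{equation}
Two solutions are \emph{congruent} if they differ by $X_j\mapsto gX_jg^*$ $(0\le j\le3)$ for a constant $g\in GL(k,\C)$.

The oriented geodesics of $\HH$ form a complex surface $Z\subset\mathbb{P}^1\times\mathbb{P}^1$, on which reversal of orientation is a real structure. It carries line bundles $\cO(a,b)$ whenever $a+b\in\mathbb{Z}$ (see Section 2). A \emph{curve} is a compact effective divisor, which need not be smooth or reduced.

\stmt{Theorem} \emph{For every real $m>0$ and every integer $k\ge1$ there are natural bijections between}
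\begin{enumerate}
\item[(i)] \emph{monopoles on $\HH$ of mass $m$ and charge $k$, up to gauge equivalence;}
\item[(ii)] \emph{Nahm data of mass $m$ and charge $k$, up to congruence;}
\item[(iii)] \emph{curves $S\subset Z$ such that}
\begin{enumerate}
\item[(a)] \emph{$S$ is real and has bidegree $(k,k)$,}
\item[(b)] \emph{$\cO_S(k+m,-k-m)$ is trivial,}
\item[(c)] \emph{$H^0(S,\cO(k-2+s,-s))=0$ for $0<s<m+2$.}
\end{enumerate}
\end{enumerate}
\emph{The curve attached to a monopole is its spectral curve. The monopole attached to Nahm data is obtained from the square integrable solutions of the linear equation} (3.1) \emph{by the projection formulas of Theorem} 4.3.

\stmt{Corollary} (1) \emph{Nahm data, sampled at unit steps in $t$, solve the Braam--Austin equations.}

(2) \emph{For all $k$ and $m$, the axially symmetric curve} (6.2) \emph{is the spectral curve of a smooth monopole of charge $k$ and mass $m$.}
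\medskip

If $X_0=1$ and $X_1,X_2,X_3$ are small, the leading terms of (1.2) are Nahm's equations. For $k=1$ the solutions are constant, and the projection formulas give Chakrabarti's monopole [C], with $|\Phi|=(m+1)\coth(m+1)\rho-\coth\rho$ at distance $\rho$ from its centre. For $k=2$ the substitution $X_0=f_0$, $X_j=f_j\sigma_j$ gives $f_j'=\kappa\prod_{l\ne j}f_l$ for $0\le j\le 3$, where $\kappa=2\av{1/\det X(n)}$ is a constant of the motion.

The model for the Theorem is Hitchin's equivalence [H1, H2] between monopoles, Nahm data and spectral curves on $\mathbb{R}^3$. On $\HH$, spectral curves were introduced by Atiyah [A] for integral mass. Murray and Singer [MS1] showed that a suitably decaying monopole of any mass is determined by a curve satisfying (a) and (b), and Murray, Norbury and Singer [MNS] added a vanishing theorem of type (c). For the description by rational maps see [A, JN]. The problem of finding a Nahm description at non-integral mass was raised by Ward [W] and by Murray and Singer [MS2], and in 2025 Sutcliffe [Su] recorded that none was known. Norbury and Rom\~ao [NR, \S2] list conditions (a)--(c), remark that they lead to an equation of Lax type, and state their sufficiency as an unproved belief. The new parts of the Theorem are the equations (1.2), the correspondence with (ii), the reconstruction of the monopole, and the sufficiency of (a)--(c).

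We take from [MS2] the dictionary between matrix pencils and line bundles, in which a Braam--Austin step is a translation in the Jacobian. The flow (1.2) interpolates these steps, much as the Toda flow interpolates the QR algorithm [Sy]. Our boundary term identity is a hyperbolic relative of a formula of Panagopoulos [P].

In Section 2 we put (1.2) in Lax form and linearize it. Section 3 treats the linear equation and its behaviour at the ends of $I$. In Section 4 we construct the monopole and verify (1.1). Section 5 derives (a)--(c) from (1.1); we give this in full so that no further decay hypotheses are needed. The proof is assembled in Section 6.

\section{The Hyperbolic Nahm Equations}

A \emph{frame} is a matrix in $SL(2,\C)$, that is, a pair of columns $(z,w)$ with $z\wedge w=z_1w_2-z_2w_1=1$. It lies over a point of $\HH=SL(2,\C)/SU(2)$. The frames over the origin are $(u,\hat u)$, where $|u|=1$ and $\hat u=(-\bar u_2,\bar u_1)$. The frames $(e^{\rho/2}z,e^{-\rho/2}w)$ trace out a unit speed geodesic $\gamma$ from $[w]$ to $[z]$; we write $\xi$ for differentiation along it. Thus $Z$ is the complement of the diagonal in the quadric $\overline Z=\{([z],[w])\}$, whose holomorphic coordinates are $z$ and $\bar w$. The geodesics through $x$ form a curve $Z_x$ of bidegree $(1,1)$.

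For $a+b\in\mathbb{Z}$, a local holomorphic section of $\cO(a,b)$ is a function of frames with $h(\lambda z,\lambda^{-1}w)=\lambda^{a+b}|\lambda|^{-2b}h(z,w)$ which is annihilated by the commuting operators
\begin{equation}\tag{2.1}
\db_1h=\partial_{\bar\epsilon}\,h(z+\epsilon w,w)|_{\epsilon=0},\qquad
\db_2h=\partial_{\epsilon}\,h(z,w+\epsilon z)|_{\epsilon=0}.
\end{equation}
For integers $a,b$ these are the usual bundles. The bundles $\cO(t,-t)$ depend holomorphically on $t$; they are the powers $L^t$ of [MS1]. Restricting functions to the frames over $x$ identifies $\cO(a,b)|_{Z_x}$ with $\cO(a+b)$. For matrix valued $h$ put
\[
h^\dagger(z,w)=h(-w,z)^* .
\]
For real $a,b$ this takes sections of $\cO(a,b)$ to sections of $\cO(b,a)$. A real curve in $Z$ has an equation $\Psi(z,w)=\overline{\Psi(w,z)}$ with $\Psi(u,u)>0$, and we always choose it so.

We use the twistor correspondence in the following form [H1, A, MS1], orienting $\HH$ accordingly. Let $\phi=i\Phi$. For a solution of the Bogomolny equation on a complex vector bundle $E$, not necessarily unitary, the solutions of the \emph{scattering equation} $(\nabla_\xi-\phi)e=0$ along geodesics form a holomorphic bundle $\cE$ on $Z$, trivial on every $Z_x$. Conversely, let $\cE$ be a holomorphic bundle on $Z$. Over the open set where $\cE|_{Z_x}$ is trivial, $E_x=H^0(Z_x,\cE)$ carries a smooth solution, whose scattering equation along $\gamma$ says that $e(\gamma)$ is constant. These constructions are mutually inverse and respect tensor operations. In rank one $\phi$ is a harmonic function, and $\cO(t,-t)$ gives $\phi=t$.

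A \emph{pencil} is a Hermitian matrix $\X$ on $\C^2\otimes\C^k$. Contracting the first factor, put $X(z,w)=w^*\X z$ and $X(u)=X(u,u)$. For unit $u$ this is $X(n)$ with $n_j=u^*\sigma_ju$. We call $\X$ \emph{nondegenerate} if $G(u)=X(u)^{-1}$ exists for all $u\ne0$. Then $S=\{\det X=0\}$ is a real curve in $Z$ of bidegree $(k,k)$, and it carries the sheaf $F$ defined by
\begin{equation}\tag{2.2}
0\to\cO(-1,-1)^k\xrightarrow{\;X\;}\cO^k\to F\to0 .
\end{equation}
By this sequence, $F(-1,0)$ and $F(0,-1)$ have no cohomology.

\stmt{Lemma 2.3} (1) \emph{Let $S\subset Z$ be real of bidegree $(k,k)$, and let $F=\cO_S(a,b)$ with $a,b$ real and $a+b=k-1$. If $F(-1,0)$ and $F(0,-1)$ have no sections, then $S$ and $F$ come from a nondegenerate pencil, unique up to sign and congruence.}

(2) \emph{For a nondegenerate pencil, $\ker\X\cong H^0(F(-2,1))$. The rank of $\X$ is $k+1$ if and only if $F\cong\cO_S(k,-1)$. The rank of $\check\X$ is $k+1$ if and only if $F\cong\cO_S(-1,k)$.}

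\begin{proof}
(1) Since $\chi(\cO_S(a,b))=k(a+b+2-k)$, the two twists have no cohomology. Hence $H^0(F(-1,-1))=H^1(F)=0$. Beilinson's spectral sequence [B] on $\mathbb{P}^1\times\mathbb{P}^1$ therefore reduces to
\[
0\to H^1(F(-1,-1))\otimes\cO(-1,-1)\to H^0(F)\otimes\cO\to F\to 0 ,
\]
with both spaces of dimension $k$. This is (2.2) for some matrix $\X$, and $\det X$ generates the Fitting ideal of $F$, which is the ideal of $S$. An isomorphism of such sheaves lifts uniquely to the resolutions, and $\operatorname{Aut}F=\C^*$ because $H^0(\cO_S)=\C$.

The transposed matrix presents $F^{-1}(k-1,k-1)=\cO_S(b,a)$. Applying the real structure, we see that $\X^*$ presents $F$. So $\X^*=g\X g'$ with $g,g'\in GL(k,\C)$. Taking adjoints gives $\X=g'^*g\,\X\, g'g^*$, so $g'g^*$ is scalar. Then $(g\X)^*$ is a multiple of $g\X$, and a multiple of $g\X$ is Hermitian. In the same way, if $\X$ and $g\X g'$ are both Hermitian, then $g'$ is a real multiple of $g^*$.

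(2) Twist (2.2) by $\cO(-2,1)$. The induced map $H^1(\cO(-3,0))^k\to H^1(\cO(-2,1))^k$ is $\X$, which proves the first assertion. If $F\cong\cO_S(k,-1)$, the kernel has dimension $h^0(\cO_S(k-2,0))=k-1$. Conversely, suppose that $W=\operatorname{im}\X$ has dimension $k+1$, and factor $X$ as
\[
\cO(-1,-1)^k\to W\otimes\cO(0,-1)\to\cO^k .
\]
On every fibre the first map is injective and the second is surjective, because $X(z)$ and $X(w)$ are invertible. The cokernel of the first is the line bundle $\cO(k,-1)$. Thus $F$ is a quotient of this line bundle with Fitting ideal $(\det X)$, so $F\cong\cO_S(k,-1)$. Finally $w^*\check\X z=\hat z^*\X\hat w$, so passing to $\check\X$ exchanges the factors of $\overline Z$.
\end{proof}

The Lax pair is built from two noncommutative logarithms of $X(u)$. As $H^1(\mathbb{P}^1,\cO)=0$, there are smooth matrix functions $P,Q$ on $\C^2\setminus0$, unique up to additive constants, with
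\[
\db P=X^{-1}\db X,\qquad \partial Q=X^{-1}\partial X,
\]
each increasing by $\log|\lambda|^2$ under $u\mapsto\lambda u$. Put $C=\frac12\av{P-Q}$, the average being over unit vectors, and
\begin{equation}\tag{2.4}
M(z,w)=\tfrac12\bigl(P(z)-Q(w)\bigr),\qquad N(z,w)=\tfrac12\bigl(Q(z)^*-P(w)^*\bigr).
\end{equation}
From now on $X$ without arguments means $X(z,w)$. We have $X^\dagger=-X$, $N^\dagger=-M$, and
\begin{equation}\tag{2.5}
\db_1M=\tfrac12G(z)X,\quad \db_1N=\tfrac12XG(z),\quad \db_2M=-\tfrac12G(w)X,\quad \db_2N=-\tfrac12XG(w).
\end{equation}

For a frame $(z,w)$ and a vector $u$, put
\[
\alpha=\overline{u\wedge w},\qquad \beta=u\wedge z .
\]
Suppose that the frame lies over the origin and $|u|=1$. In the basis $u,\hat u$ we then have $z=(\alpha,\beta)$ and $w^*=(-\beta,\alpha)$. Write $\vec X=\left(\begin{smallmatrix}K&L\\ L^*&-K\end{smallmatrix}\right)$ in this basis. Cauchy's formula for a smooth function on the sphere reads $h(z)=\av h+\av{(\alpha/\beta)\,\db_1h(u,\hat u)}$. Applying it and its conjugate to $P$ and $Q$, and writing $G=G(u)$, we get
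\begin{equation}\tag{2.6}
\begin{gathered}
M=C+\av{GJ},\qquad N=-C^*+\av{JG},\qquad J=\frac{\alpha^2L^*+\beta^2L}{2\alpha\beta},\\
X=\alpha^2L^*-\beta^2L-2\alpha\beta K .
\end{gathered}
\end{equation}
We fix the constants in $P$ and $Q$ by $\av P=\av Q=0$.

\stmt{Proposition 2.7} \emph{The equations} (1.2) \emph{are equivalent to $X'=NX-XM$.}

\begin{proof}
The function $NX-XM$ is smooth on $(\C^2\setminus0)^2$ and homogeneous of bidegree $(1,1)$ in $z,\bar w$. By (2.5) it is holomorphic. So it is bilinear, and by (2.4) it is a Hermitian pencil. Such a pencil is determined by its values on frames over the origin, which give its vector part, and by its average on the diagonal, which gives its scalar part.

Over the origin, expanding both sides shows that
\begin{align*}
JGX-XGJ&=\alpha\beta(LGL^*-L^*GL)+KG(\alpha^2L^*+\beta^2L)-(\alpha^2L^*+\beta^2L)GK\\
&=-w^*\vec XG\vec Xz .
\end{align*}
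So the vector part of $NX-XM$ is that of $-\vec XG_0\vec X$. This is the first line of (1.2).

On the diagonal, $X(z)=|\alpha|^2X(u)+\bar\alpha\beta L+\alpha\bar\beta L^*+|\beta|^2X(\hat u)$, so the average over $z$ of $X(z)\alpha/\beta$ is $L/2$. Cauchy's formula then gives $\av{XP}=\frac12\av{LGL^*}$, and similarly $\av{XQ}=\frac12\av{L^*GL}$. The scalar part is therefore $\frac12\av{L^*GL-LGL^*}$. At $n=(0,0,1)$ we have $L=X_1-iX_2$ and the integrand is $-i(X_1GX_2-X_2GX_1)$. By rotational covariance we obtain the second line of (1.2).
\end{proof}

\stmt{Proposition 2.8} \emph{Along a nondegenerate solution of} (1.2) \emph{the curve $S$ is constant, and there are isomorphisms $F_t\cong F_0(-t,t)$ which preserve the pairing
\[
(b,a)\mapsto (\Psi\, b^\dagger X^{-1}a)|_S\in\cO_S(k-1,k-1)
\]
of local sections.}

\begin{proof}
Solve $U'=NU$, $U(0)=1$, at each frame. Then $X_t=UX_{t=0}\,U^\dagger$, so $S$ is constant. Under $(z,w)\mapsto(\lambda z,\lambda^{-1}w)$ the matrix $U$ is multiplied by $|\lambda|^{2t}$. By (2.5), $(U^{-1}\db_jU)'=U^{-1}(\db_jN)U$ has the form $X_{t=0}\cdot(\text{smooth})$, and hence so has $U^{-1}\db_jU$.

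Sections of $F$ can be described as smooth vectors $y$ with $\db y\in X\cdot(\text{smooth})$, taken modulo $X\cdot(\text{smooth})$. Indeed, if $\db y=X\theta$ then $\theta$ is closed, so locally $\theta=\db y_1$ and $y-Xy_1$ is holomorphic. Also, if $Xy_1$ is holomorphic with $y_1$ smooth, then $y_1$ is holomorphic. In this description $y\mapsto U^{-1}y$ is an isomorphism $F_t\to F_0(-t,t)$. It preserves the pairing because $X_t=UX_{t=0}\,U^\dagger$.
\end{proof}

\stmt{Proposition 2.9} \emph{Nondegenerate solutions of} (1.2) \emph{and} (1.3) \emph{on $I$, up to sign and congruence, correspond bijectively to curves satisfying} (a)--(c). \emph{For such a solution}
\begin{equation}\tag{2.10}
F_t\cong\cO_S(k-1+T-t,\;t-T)\cong\cO_S(-T-t,\;k-1+T+t).
\end{equation}

\begin{proof}
By Lemma 2.3(2) and Proposition 2.8, the two rank conditions are equivalent to the two descriptions of $F_t$ in (2.10). Together these give (b). The vanishing of $H^0(F_t(-1,0))$ and $H^0(F_t(0,-1))$ for $t\in I$ is (c) for $s\in(0,m+1)$ and $s\in(1,m+2)$ respectively.

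Conversely, assume (a)--(c) and define $F_t$ by (2.10). By Lemma 2.3(1), each $F_t$ with $t\in I$ comes from a pencil. Solve (1.2) starting from a pencil for $F_0$. Suppose that its maximal interval of nondegenerate existence has an endpoint $t_1\in I$. Solve also from a pencil for $F_{t_1}$. At a common time both solutions present $F_t$, so they agree there after a change of sign and a congruence. These operations preserve (1.2), so the first solution continues past $t_1$, a contradiction. Uniqueness follows from Lemma 2.3(1) at $t=0$.
\end{proof}

\section{The Linear Problem}

Fix a solution as in Proposition 2.9. We do not yet assume that $X(u)$ is definite.

Let $x\in\HH$ and choose $g\in SL(2,\C)$ over $x$. Let $\vec X^g$ and $G_0^g$ be formed from the pencil $(g^*\otimes1)\X(g\otimes1)$. Its logarithms are $P\circ g$ and $Q\circ g$, and we put $C^g=\frac12\av{P\circ g-Q\circ g}$. The linear equation attached to $x$ is
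\begin{equation}\tag{3.1}
v'+\bigl((C^g)^*+\vec X^gG_0^g\bigr)v=0,\qquad v:I\to\C^2\otimes\C^k .
\end{equation}
To compare different points, consider pairs $\Xi=(\Xi_1,\Xi_2)$ of $\C^k$-valued functions of $(t,u)\in I\times(\C^2\setminus0)$, which are multiplied by $\lambda^{-1}$ and $\bar\lambda^{-1}$ respectively under $u\mapsto\lambda u$. Put
\[
(\tilde\Xi,\Xi)_t=\av{\tilde\Xi_1^*G\,\Xi_1+\tilde\Xi_2^*G\,\Xi_2},\qquad
\Theta\,\Xi=\bigl((t-\tfrac12)\Xi_1,\ (t+\tfrac12)\Xi_2\bigr).
\]
A solution of (3.1) defines such a pair, independently of the choice of $g$, by
\begin{equation}\tag{3.2}
\Xi_1(t,gu)=u^*v(t),\qquad \Xi_2(t,gu)=\hat u^*v(t)\qquad(|u|=1).
\end{equation}
The average of a function which scales by $|\lambda|^{-4}$ is invariant under $SL(2,\C)$. In particular $(\Xi,\Xi)_t=v^*G_0^gv$. Define $y$ on the frames over $x$ by $y(gz,g\hat z)=\hat z^*v$.

\stmt{Lemma 3.3} \emph{At each frame over $x$ we have $y=\alpha\Xi_2-\beta\Xi_1$ for all $u$, and}
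\[
y'=Ny-\tfrac12X\av{G\,(\Xi_1/\alpha+\Xi_2/\beta)} .
\]

\begin{proof}
The statement is covariant, so we may take $g=1$, provided that we allow any value of $C$. The first formula is $y=w^*v$ written in the basis $u,\hat u$. By (2.6) and (3.1),
\[
Ny-y'=\av{JGy+w^*\vec XGv}.
\]
In the integrand the coefficient of $G\Xi_1$ is $-\beta J-\beta K+\alpha L^*=X/2\alpha$, and the coefficient of $G\Xi_2$ is $\alpha J-\beta L-\alpha K=X/2\beta$.
\end{proof}

\stmt{Proposition 3.4} \emph{Let $(z,w)$ and $(e^{\rho/2}z,e^{-\rho/2}w)$ be frames over $x$ and $\tilde x$, on a geodesic $\gamma\notin S$. Let $v$ and $\tilde v$ solve} (3.1) \emph{at $x$ and $\tilde x$. With $y$ evaluated at the first frame and $\tilde y^\dagger$ at the second,}
\[
\frac{d}{dt}\bigl(e^{\rho t}\,\tilde y^\dagger X^{-1}y\bigr)=-(\tilde\Xi,e^{\rho\Theta}\Xi)_t .
\]

\begin{proof}
Passing to the second frame replaces $\alpha,\beta,N,X$ by $e^{-\rho/2}\alpha,\ e^{\rho/2}\beta,\ N+\rho,\ X$. Hence $e^{\rho t}y$ and $e^{\rho\Theta}\Xi$ satisfy both formulas of Lemma 3.3 at the second frame. As we use nothing else about them, we may assume $\rho=0$. Since $\alpha^\dagger=\beta$ and $\beta^\dagger=-\alpha$, the same lemma gives
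\[
\tilde y^\dagger=\alpha\tilde\Xi_1^*+\beta\tilde\Xi_2^*,\qquad
(\tilde y^\dagger)'=-\tilde y^\dagger M+\tfrac12\av{(\tilde\Xi_1^*/\beta-\tilde\Xi_2^*/\alpha)\,G}X .
\]
By Proposition 2.7, $(X^{-1})'=MX^{-1}-X^{-1}N$. So the terms containing $M$ and $N$ cancel, and $2(\tilde y^\dagger X^{-1}y)'$ is the average of
\[
(\tilde\Xi_1^*/\beta-\tilde\Xi_2^*/\alpha)\,G\,(\alpha\Xi_2-\beta\Xi_1)-(\alpha\tilde\Xi_1^*+\beta\tilde\Xi_2^*)\,G\,(\Xi_1/\alpha+\Xi_2/\beta).
\]
This equals $-2(\tilde\Xi_1^*G\Xi_1+\tilde\Xi_2^*G\Xi_2)$.
\end{proof}

We now choose bases in which the ends of $I$ can be examined. Fix the two isomorphisms (2.10) at $t=0$ and propagate them by Proposition 2.8. A section $a$ of $F_t$ then has images $a_+$ and $a_-=fa_+$, where $f$ is a nowhere vanishing section of $\cO_S(-k-m,k+m)$ independent of $t$. Use (2.10) to define $F_t$ for all $t\in\C$, and put $V_t=H^0(F_t)$. For $t\in I$ this is $\C^k$. Since $H^1(F_{\pm T})=0$, the $V_t$ form a holomorphic vector bundle near $\pm T$. Limits and poles at $\pm T$ will always refer to a holomorphic frame of this bundle. For $a\in V_T$, the section $a_+$ is an arbitrary polynomial of degree $k-1$ in $z$. For $a\in V_{-T}$, the section $a_-$ is such a polynomial in $\bar w$.

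For $a,b\in V_t$ put $\Gamma_t(b,a)=b^*X^{-1}a$. Then $\Psi\Gamma_t(b,a)$ is a polynomial of bidegree $(k-1,k-1)$, so it is determined by its restriction to $S$. By Proposition 2.8 and $H^0(\cO_S)=\C$,
\begin{equation}\tag{3.5}
\Psi\,\Gamma_t(b,a)|_S=(-1)^{k-1}c_+\,b_+^\dagger a_+=c_-\,b_-^\dagger a_-
\end{equation}
with nonzero constants $c_\pm$ independent of $t$. Consequently $\Gamma_t$ is real analytic in $t$ up to and including the endpoints, where
\begin{equation}\tag{3.6}
\Gamma_T(b,a)=c_+\frac{\overline{b_+(w)}\,a_+(z)}{\Psi(z,w)},\qquad
\Gamma_{-T}(b,a)=c_-\frac{\overline{b_-(z)}\,a_-(w)}{\Psi(z,w)} .
\end{equation}
The constants are real because $\Gamma_t$ is Hermitian on the diagonal. Thus $G(u)$ tends to a form of rank one, but its average $G_0^g$ tends to a definite form.

Call $x$ \emph{ordinary} if $Z_x$ is not a component of $S$. All but at most $k$ points are ordinary, and for these $S_x=S\cap Z_x$ has length $2k$. The rule $v\mapsto y_+|_{S_x}$ defines maps
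\[
R_t:\C^2\otimes V_t\to H^0(S_x,\cO(k)),
\]
holomorphic in $t$ near $\pm T$. Restricting (2.2), twisted by $\cO(0,1)$, to $Z_x$ shows that $R_t$ is invertible for $t\in I$. By Lemma 3.3, $(U^{-1}y)'$ is $X_{t=0}$ times a bounded function on the frames over $x$. By Riemann's extension theorem the class of $U^{-1}y$ on $S_x$ is constant. Hence \emph{the solutions of} (3.1) \emph{are exactly the $v(t)$ for which $R_tv(t)$ is constant.}

\stmt{Lemma 3.7} \emph{For ordinary $x$, the poles of $R_t^{-1}$ at $\pm T$ are at most simple. A solution of} (3.1) \emph{is regular at $\pm T$ if and only if $y_\pm|_{S_x}$ is the restriction of a polynomial of degree $k$ on $Z_x$.}

\begin{proof}
Take $x$ to be the origin and consider $T$. The other end is treated in the same way, with $z$ and $\bar w$ exchanged. Suppose that a solution $v=(v_1,v_2)$ has a pole of order $d\ge1$. Since $G_0$ has a definite limit, $v^*G_0v$ has a pole of order exactly $2d$. By Proposition 3.4,
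\[
\mathcal B(t)=y^\dagger X^{-1}y=\Gamma_t(z^*v,w^*v)
\]
has a pole of order $2d-1$.

On the other hand, $w^*v=z_1v_2-z_2v_1$ on $Z_x$. So by (3.5), $\Psi\mathcal B$ is the value of a polynomial of bidegree $(k+1,k-1)$ whose restriction to $S$ is a constant multiple of
\[
(z_1v_1^\dagger+z_2v_2^\dagger)(z_1v_2-z_2v_1).
\]
Polynomials of this bidegree are determined by their restrictions to $S$. The second factor is a section of $F_t(1,0)$ whose restriction to $S_x$ is constant. It has no pole: the restriction map $H^0(F_t(1,0))\to H^0(S_x,\cO(k))$ remains invertible at $T$, because $F_T(0,-1)=\cO_S(k-1,-1)$ has no cohomology. Hence the pole of $\mathcal B$ has order at most $d$, and $d=1$.

If $v$ is regular, then $R_tv$ lies in the image of $R_T$, which consists of the polynomials of degree $k$. Conversely $R_t^{-1}R_T=1+R_t^{-1}(R_T-R_t)$ is regular, since the pole is simple.
\end{proof}

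\stmt{Proposition 3.8} \emph{The matrices $X(u)$ are definite. Thus, after a change of sign if necessary, the solution is Nahm data.}

\begin{proof}
We may assume $k\ge2$. Take an ordinary point as origin. Regard $V_T$ as the polynomials of degree $k-1$ in $u$. The kernel of $R_T$ consists of the vectors $v_0=(u_1h,u_2h)$ with $h$ of degree $k-2$. Write $R_tv_0=(T-t)y_0+O((T-t)^2)$. By Lemma 3.7 the solution $v=R_t^{-1}y_0$ equals $v_0/(T-t)+O(1)$.

Put $a=(z\wedge u)h$ and $b=(w\wedge u)h$, so that $w^*v_0=a$ and $z^*v_0=-b$. By (3.6), $\Gamma_T(\cdot,a)$ and $\Gamma_T(b,\cdot)$ vanish at $(z,w)$. Therefore $\mathcal B(t)=\Gamma_T'(b,a)/(T-t)+O(1)$. Comparing the double poles in Proposition 3.4 gives
\[
\Gamma_T'(b,a)(z,w)=-c_+\av{|h(u)|^2/\Psi(u,u)} .
\]
The right side does not depend on the choice of origin. So this holds for a dense set of $(z,w)$, and by continuity it holds for $w=z$.

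The form $\Gamma_T$ at $(z,z)$ has rank one and the sign of $c_+$. Its kernel consists of the polynomials $(z\wedge u)h$, and there $-\Gamma'_T$ is definite with the sign of $c_+$. Hence $G(z)$ is definite for $t<T$ close to $T$. Its signature is independent of $t$ and $z$.
\end{proof}

\section{The Absence of Singularities}

Let $S\subset Z$ be a real curve of bidegree $(k,k)$ and $f$ a trivialization of $\cO_S(-k-m,k+m)$. Define a rank two bundle on $Z$ by
\begin{equation}\tag{4.1}
\cE=\{(p,q)\in\cO(k+\mu,-\mu)\oplus\cO(-\mu,k+\mu):\ q=fp\text{ on }S\}.
\end{equation}
Its determinant is trivialized by $e\wedge\tilde e=(p\tilde q-q\tilde p)/\Psi$. For ordinary $x$, a section over $Z_x$ is a pair of polynomials of degree $k$ with $q=fp$ on $S_x$. Away from $S$ put
\begin{equation}\tag{4.2}
H(\tilde e,e)=\bigl(\tilde q^\dagger q+(-1)^k\tilde p^\dagger p\bigr)/\Psi .
\end{equation}

Now let $S$ and $f$ come from Nahm data. The constants $c_\pm$ are positive, and we rescale the isomorphisms (2.10) so that $c_\pm=1$. Let $\mathcal H$ be the Hilbert space of pairs $\Xi$ with $\|\Xi\|^2=\int_I(\Xi,\Xi)_t\,dt<\infty$.

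\stmt{Theorem 4.3} \emph{For ordinary $x$, the solutions of} (3.1) \emph{with $\|\Xi\|<\infty$ form a two-dimensional subspace $E_x\subset\mathcal H$. If $\Pi$ is the orthogonal projection onto $E_x$, then
\[
d_A=\Pi\,d,\qquad i\Phi=\Pi\,\Theta\,\Pi
\]
is an} SU(2) \emph{solution of the Bogomolny equation which extends smoothly to all of $\HH$. Its twistor bundle is} (4.1), \emph{and its metric is} (4.2).

\begin{proof}
Since $G_0^g$ has definite limits, a solution has finite norm exactly when it is regular at both ends. By Lemma 3.7 this means that $y_+$ and $y_-=fy_+$ are restrictions of polynomials $p$ and $q$ of degree $k$. These are unique, as $S_x$ has length $2k>k$. Thus $E_x\cong H^0(Z_x,\cE)$. On the frames over $x$, the polynomials $p$ and $q$ are the values of $y_+$ at $t=T$ and of $y_-$ at $t=-T$.

Integrate Proposition 3.4 over $I$ and use (3.6). The result is
\begin{equation}\tag{4.4}
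(\tilde\Xi,e^{\rho\Theta}\Xi)_{\mathcal H}=H(\tilde e,e)(\gamma)\qquad(\gamma\notin S).
\end{equation}
To check the exponential factors, note that at $\pm T$ there is a factor $e^{\pm\rho T}$, and a further factor $e^{\pm\rho(k-1)/2}$ from evaluating $b_\pm^\dagger$ at the second frame. Their product $e^{\pm\rho(\mu+k/2)}$ is exactly the factor by which $p$ and $q$, as elements of the fibres in (4.1), change between the two frames.

Taking $\rho=0$, we see that a section of $\cE|_{Z_x}$ which vanishes at some $\gamma\notin S$ has $\|\Xi\|=0$, and so is zero. A nontrivial rank two bundle of degree zero on $\mathbb{P}^1$ has a nonzero section vanishing at any given point. Hence $\cE|_{Z_x}$ is trivial, and the twistor correspondence gives a solution on the set of ordinary points. By (4.2), $|e\wedge\tilde e|=1$ for an orthonormal basis of $E_x$.

By Lemma 3.7, $\det R_t$ vanishes at $\pm T$ to the constant order $k-1$. So $(t\mp T)R_t^{-1}$ is smooth in $(t,x)$ near $\pm T$, and the embedding of $E$ in $\mathcal H$ is smooth. The right side of (4.4) depends on $e$ only through $e(\gamma)$. Comparing with the case $\rho=0$ at $\tilde x$, we conclude that the scattering equation carries $\Xi\in E_x$ to $\Pi_{\tilde x}e^{\rho\Theta}\Xi$. Differentiating at $\rho=0$ gives $\nabla_\xi-\phi=\Pi(\xi-\Theta)$ for all but finitely many directions at $x$, and hence for all. The parts odd and even in the direction are the stated formulas. In particular the solution is unitary, and it is an SU(2) solution because $\det\cE$ is trivial.

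Finally let $x_0$ be a point which is not ordinary. For $\gamma$ near $Z_{x_0}$, measure $\cE_\gamma$ by the metric of $E$ at the point where $\gamma$ leaves a fixed small ball about $x_0$. This is a continuous metric on $\cE$. We have $\|\phi\|\le\|\Theta\|=T+\frac12$. So for $x\ne x_0$ near $x_0$ and unit $e\in E_x$, the values $e(\gamma)$ are uniformly bounded, first for $\gamma\in Z_x$ missing $x_0$ and then by continuity for all $\gamma\in Z_x$. By Montel's theorem, orthonormal bases of $E_x$ converge along a sequence $x\to x_0$ to two sections over $Z_{x_0}$ with $|e\wedge\tilde e|=1$. Thus $\cE|_{Z_{x_0}}$ is trivial and the solution extends smoothly. Its metric is parallel, so it extends as well.
\end{proof}

We turn to the behaviour of (4.1) at infinity, for any $S$ and $f$. Let $x_0$ lie at a large distance $\rho$ from the origin in the direction $n$, and put
\[
r=e^{-\rho},\qquad\varepsilon=r^{m+1}.
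\]
All estimates will be uniform in $n$. After a rotation, $n=[0:1]$ and the frames over $x_0$ are $\operatorname{diag}(r^{1/2},r^{-1/2})\,(u,\hat u)$. Put $\zeta=z_2/z_1$, $\eta=\bar w_1/\bar w_2$ and $\tau=u_2/u_1$. On $Z_{x_0}$ we have $\tau=r\zeta$ and $\eta=-r^2\zeta$.

Write $\Psi=z_1^k\bar w_2^k\,\psi(\zeta,\eta)$. On the line $[w]=n$, which is $\eta=0$, the polynomial $\psi$ has degree $k$ and leading coefficient $c(n)=\Psi(n,n)>0$. So $\psi(\zeta,-r^2\zeta)$ has $k$ bounded zeros $\zeta_j$. They make up one half $S'$ of $S_{x_0}$, and the other half $S''$ consists of the reversed geodesics. The equations of the two halves are
\[
p_0=\prod(u_2-r\zeta_ju_1),\qquad q_0=\prod(u_1+r\bar\zeta_ju_2).
\]
We have $q_0^\dagger=p_0$ and $p_0^\dagger=(-1)^kq_0$. Comparison on a large fixed circle in the $\zeta$ plane gives
\[
\Psi|_{Z_{x_0}}=(c(n)+O(r^2))\,r^{-k}p_0q_0 .
\]
By Weierstrass division, a section of $\cO_S(a,b)$ is represented near $\eta=0$ by $z_1^{a+b}(\bar w_2/z_1)^b\,h(\zeta,\eta)$, where $h$ is holomorphic and is a polynomial of degree less than $k$ in $\zeta$. We use the principal power of $\bar w_2/z_1=|w_2|^2(1-\zeta\bar\eta)$. On $Z_{x_0}$ this representative is
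\begin{equation}\tag{4.5}
r^{(a-b)/2}\,u_1^{a+b}\,h(\tau/r,-r\tau).
\end{equation}

\stmt{Lemma 4.6} \emph{For large $\rho$, the space $H^0(Z_{x_0},\cE)$ has a basis
\[
e_1=\bigl(p_0+O(\varepsilon^2),\,O(\varepsilon)\bigr),\qquad e_2=\bigl(O(\varepsilon),\,q_0+O(\varepsilon^2)\bigr).
\]
On $|\tau|=1$ we have $H(e_j,e_j)=r^k(c(n)^{-1}+O(r^2))$ and $H(e_1,e_2)=O(r^k\varepsilon)$.}

\begin{proof}
By (4.5), $f^{-1}$ is represented on $S'$ by a function which is $O(r^{k+m-(k-1)})=O(\varepsilon)$ for $|\tau|\le2$. The condition $p=f^{-1}q$ on $S'$ therefore says that the remainder of $p$ on division by $p_0$ is the image of $q$ under a linear map of norm $O(\varepsilon)$. Applying (4.5) to $f^\dagger$ gives the corresponding statement on $S''$: the remainder of $q$ on division by $q_0$ is $O(\varepsilon)$ times $p$. The two quotients are constants and may be prescribed freely. This gives the basis, and the values of $H$ follow.
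\end{proof}

\stmt{Proposition 4.7} \emph{The solution of Theorem} 4.3 \emph{satisfies} (1.1) \emph{and has charge $k$. The solutions of the scattering equation which decay at the forward and backward ends are the subbundles $\{p=0\}$ and $\{q=0\}$. The divisor on which they coincide, which is the spectral curve, is $S$.}

\begin{proof}
Carry out the construction of $e_1,e_2$ on $Z_x$ for all $x$ within a small fixed distance of $x_0$, keeping the coordinate $\tau=r\zeta$. The polynomial $p_0$ and the remainders are given by Cauchy integrals over $|\tau|=1$, and likewise on the other half. So the estimates for $e_1,e_2$ hold together with their derivatives in $x$. As $r\to0$, in the frames rescaled as above, $p_0$ and $q_0$ tend to the restrictions of the fixed sections $z_2^k$ and $\bar w_2^k$. Thus $e_1$ and $e_2$ tend to the standard trivializations of the bundles $z_2^k\,\cO(\mu,-\mu)$ and $\bar w_2^k\,\cO(-\mu,\mu)$.

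Let $Y(x,\gamma)$ be the matrix with columns $e_1(\gamma),e_2(\gamma)$. In this basis $A(\xi)-\phi=Y^{-1}\xi Y$. The directions with $|\tau|$ near $1$ suffice to determine $A$ and $\phi$, and for them $Y$ is uniformly invertible and diagonal up to $O(\varepsilon)$. So $A$ and $\phi$ are bounded and diagonal up to $O(\varepsilon)$ in $C^1$, and $\phi\to\operatorname{diag}(\mu,-\mu)$. The basis is nearly orthonormal up to a common factor. Hence
\[
|\Phi|\to m,\qquad |d_A(\Phi/|\Phi|)|=O(\varepsilon).
\]

Let $\Delta$ denote the nonpositive Laplacian. The Bogomolny equation gives $\Delta_A\Phi=0$, so $\Delta|\Phi|=|\Phi|\,|d_A(\Phi/|\Phi|)|^2=O(r^{2m+2})$. Comparison with $C_1(\coth\rho-1)-C_2r^{2m+2}$ yields $m-|\Phi|\le Cr^2$. Also $\Delta|\Phi|^2=2|d_A\Phi|^2$. Integrating twice, the mean of $m^2-|\Phi|^2$ on the sphere of radius $\rho$ is at least
\[
\frac{\coth\rho-1}{2\pi}\int_{B_\rho}|d_A\Phi|^2\,dV .
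\]
So the energy is finite.

Along the outgoing radial geodesic, which is $u_1=0$, the line $\{p=0\}$ is spanned by $e_2+O(\varepsilon)e_1$. It approaches the negative eigenline of $\phi$, so its solutions decay exponentially. No other solutions do, since the determinant is constant. The origin was arbitrary, so this applies to every geodesic. The same argument applies to $\{q=0\}$ at the backward end. The two subbundles are generated by $(0,\Psi)$ and $(\Psi,0)$, whose wedge product is $-\Psi$. Finally, on a large sphere the negative eigenbundle is isomorphic to $\{p=0\}$ restricted to the radial geodesics, which has degree $-k$.
\end{proof}

\section{The Spectral Curve}

In this section $(A,\Phi)$ is any monopole of mass $m$ and charge $k\ge1$, and $\cE$ is its twistor bundle. The conclusions are modelled on those of [MS1, MNS], but only (1.1) is assumed.

By the maximum principle $|\Phi|\le m$. Bochner's formula gives $\Delta|d_A\Phi|\ge-C(1+|d_A\Phi|)|d_A\Phi|$, so finite energy and Moser iteration on unit balls imply $|d_A\Phi|\to0$ at infinity (cf.\ [JT]). Outside a large ball $B$, split $E=E_+\oplus E_-$ into eigenbundles of $\phi$. A line of solutions of the scattering equation, written as the graph of $\theta:E_-\to E_+$, obeys a Riccati equation
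\[
\xi\theta=|\Phi|\,\theta+b+\bar b\,\theta^2,\qquad |b|\le C|d_A\Phi| .
\]
If $B$ is large enough, the backward flow maps the disc $|\theta|\le1$ into its interior and contracts it exponentially. So on a ray missing $B$ exactly one solution stays in the disc, and it satisfies $|\theta|\le C\sup|b|$, the supremum being over the ray. It is the line $\ell^+\subset\cE_\gamma$ of solutions which decay at the forward end. The backward end defines $\ell^-$. The quaternionic structure of $E$ induces an antiholomorphic map of $\cE$ which covers the real structure of $Z$ and exchanges $\ell^+$ and $\ell^-$.

\stmt{Lemma 5.1} \emph{The subbundles $\ell^\pm$ are holomorphic and have degree $-k$ on $Z_x$. They coincide along a real curve $S\subset Z$ of bidegree $(k,k)$.}

\begin{proof}
Let $\gamma$ range over a relatively compact open set $\mathcal K\subset Z$. Let $\ell_R(\gamma)$ be the line of solutions which lie in $E_-$ where $\gamma$ leaves the ball $B_R$. Then $\ell_R\to\ell^+$ uniformly as $R\to\infty$.

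Since $\phi$ preserves $E_-$, the derivative $\db\ell_R$, computed at the exit point, is the $(0,1)$ part of the pullback of the second fundamental form of $E_-$ by the exit map. In angular coordinates the exit map converges in $C^1$ to the submersion $\gamma\mapsto[z]$. So $|\db\ell_R|\le Ce^R|d_A\Phi|$ at the exit point. The backward Riccati flow contracts, so the same bound holds in a fixed metric on $\cE|_{\mathcal K}$. Therefore
\[
\|\db\ell_R\|^2_{L^2(\mathcal K)}\le C\int_{\partial B_R}|d_A\Phi|^2 .
\]
By finite energy this tends to zero along a sequence. Hence $\ell^+$ is holomorphic, and so is $\ell^-$.

On radial geodesics $\ell^+$ is isomorphic to $E_-$ on a large sphere. Being a subbundle of a trivial bundle on $Z_x$, it has degree $-k$. On a geodesic missing $B$, the lines $\ell^+$ and $\ell^-$ lie in disjoint cones about $E_-$ and $E_+$. So the divisor $S$ of $\ell^+\otimes\ell^-\to\det\cE$ is compact, and therefore algebraic. It is real and $S\cdot Z_x=2k$.
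\end{proof}

\stmt{Proposition 5.2} \emph{We have $\ell^+\cong\cO(-k-\mu,\mu)$. The curve $S$ satisfies} (b), \emph{and for a suitable $f$ the bundle $\cE$ is} (4.1), \emph{with metric} (4.2).

\begin{proof}
The line bundle $\Lambda=\ell^+(k+\mu,-\mu)$ has degree zero on each $Z_x$. It corresponds to a rank one solution, with connection form $a$ and harmonic Higgs field $\varphi$. Its conjugate under the real structure is $\ell^-(-\mu,k+\mu)$ and has Higgs field $-\bar\varphi$. The product of the two bundles is trivial, because $\ell^+\otimes\ell^-\cong\cO(-k,-k)$. So $\varphi$ is real. We show that it tends to zero at infinity.

A frame for the rank one solution is a family of $E_x$-valued polynomials $\pi_x$ of degree $k$ on $Z_x$ which span $\ell^+$. By the definition of $a$ and $\varphi$,
\[
(\nabla_\xi-\phi-\mu-k/2)\,\pi=(a(\xi)-\varphi)\,\pi .
\]
On the unit tangent bundle of $\HH$ it follows that
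\[
\xi\log|\pi|=\frac{(\pi,\phi\pi)}{|\pi|^2}+\mu+\frac k2+\operatorname{Re}a(\xi)-\varphi .
\]
Multiply by a fixed radial bump function $\chi$ of integral one, centred at $x_0$, and integrate. The geodesic flow preserves volume, $a(\xi)$ is odd in the direction, and $\varphi$ has the mean value property. Thus
\begin{equation}\tag{5.3}
\varphi(x_0)=\mu+\frac k2+\int\chi\av{\frac{(\pi,\phi\pi)}{|\pi|^2}}dV+\int\nabla\chi\cdot\av{\nu\log|\pi_x(\nu)|}dV ,
\end{equation}
where the averages are over unit tangent vectors $\nu$ at $x$. Both averages are unchanged when $\pi_x$ is rescaled.

Let $x\to\infty$, and let $\rho$ be the distance from the origin. A ray from $x$ whose direction stays away from $-\nabla\rho$ remains far from $B$. For such directions $\ell^+\to E_-$. So the first integral in (5.3) tends to $-\mu$.

For the second, normalize $\pi_x$ to have norm one and take a subsequential limit in unitary bases adapted to $E_\pm$ and $\nabla\rho$. The $E_+$ component of the limit is zero. By Hurwitz's theorem its $E_-$ component can vanish only at $\nu=-\nabla\rho$. Hence, up to an additive constant, $\log|\pi_x|$ tends in $L^1(S^2)$ to $\frac k2\log(1+\nu\cdot\nabla\rho)$. Since $\frac12\int_{-1}^1t\log(1+t)\,dt=\frac12$, we obtain $\av{\nu\log|\pi_x|}=\frac k4\nabla\rho+o(1)$. As $\Delta\rho\to2$, the second integral tends to $-k/2$.

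Thus $\varphi\to0$ at infinity, so $\varphi=0$. The rank one solution is then flat and $\Lambda$ is trivial.

Wedge product with $\ell^+$ and $\ell^-$ now gives a map $e\mapsto(p,q)$ from $\cE$ to $\cO(k+\mu,-\mu)\oplus\cO(-\mu,k+\mu)$, with determinant a constant multiple of $\Psi$. The equality $\ell^+|_S=\ell^-|_S$ gives a trivialization $f$ with $q=fp$ on $S$. This proves (b). Comparing determinants shows that the image is all of (4.1).

The inner product of solutions along $\gamma$ and along its reverse is constant, and it gives a nondegenerate holomorphic pairing of $\tilde e^\dagger$ with $e$. It vanishes when the two solutions decay at the same point of the sphere at infinity. So off $S$ it has the form $(c'\tilde q^\dagger q+(-1)^kc''\tilde p^\dagger p)/\Psi$. Taking $e=(0,\Psi)$ and $e=(\Psi,0)$ in local frames shows that $c'$ and $c''$ are holomorphic on $Z$. They are constant, because any two of the compact curves $Z_x$ meet. They are positive by Lemma 4.6, and we rescale $p,q,f$ to make them $1$.
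\end{proof}

\stmt{Proposition 5.4} \emph{The curve $S$ satisfies} (c).

\begin{proof}
Let $\omega\in H^0(S,\cO(k-2+s,-s))$ with $0<s<m+2$. Replacing $\omega$ by $(f\omega)^\dagger$ replaces $s$ by $s'=m+2-s$. So we may assume $s\le s'$.

\emph{Step 1: a solution of a Laplace equation.} Cover a neighbourhood of $Z_x$ by two Stein sets which meet $Z_x$ in overlapping discs, and extend $\omega$ to holomorphic sections $\omega_0,\omega_1$ on them. Define $\Omega(x)\in E_x^*$ by
\[
\Omega(e)=\frac1{2\pi i}\oint\frac{(\omega_0-\omega_1)\,q}{\Psi}\;z\wedge dz,\qquad e=(p,q).
\]
This does not depend on the choices and is smooth on $\HH$. For ordinary $x$ it is the sum of the residues of $(\omega q/\Psi)\,z\wedge dz$ on $S_x$.

The integrand is a holomorphic section of $\cE^*(s-\mu-2,\mu-s)$. Let $\phi^\vee$ be the Higgs field of $E^*$, and put $\phi_s=\phi^\vee+s-\mu-1$. Fix a point $[z]$ of the contour and use upper half space coordinates $(\kappa,x_3)\in\C\times\mathbb{R}^+$ with $[z]=\infty$. The normalization of $z$ at $x$ contributes a factor $x_3$ to $z\wedge dz$. As a function of $x$, the integrand is thus annihilated by $\nabla_{\bar\kappa}$ and by $x_3\nabla_3-\phi_s-1$. Now
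\[
\Delta_A=(x_3\nabla_3)^2-2x_3\nabla_3+4x_3^2\nabla_\kappa\nabla_{\bar\kappa}-2x_3^2F_{\kappa\bar\kappa},
\]
and $2x_3^2F_{\kappa\bar\kappa}=x_3\nabla_3\phi^\vee$ by the Bogomolny equation. It follows that
\begin{equation}\tag{5.5}
\Delta_A\Omega=(\phi_s^2-1)\,\Omega .
\end{equation}

\emph{Step 2: its asymptotics.} Use the notation of Lemma 4.6. Represent $\omega$ by $h$ as in (4.5), and let $h_{k-1}$ be the coefficient of $\zeta^{k-1}$ in $h(\zeta,0)$. The residues on $S'$ sum to
\[
\frac{r^{k/2+s}}{2\pi i}\oint\frac{h(\zeta,-r^2\zeta)\;q(1,r\zeta)}{\psi(\zeta,-r^2\zeta)}\,d\zeta ,
\]
taken over a large fixed circle. For $e_2$ this is $r^{k/2+s}(h_{k-1}/c(n)+O(r^2))$, and for $e_1$ it is $O(r^{k/2+s}\varepsilon)$. On $S''$ we have $\omega q=(f\omega)p$. By symmetry these residues contribute $O(r^{k/2+s'})$ for $e_1$ and $O(r^{k/2+s'}\varepsilon)$ for $e_2$. With the continuous function $a(n)=|h_{k-1}|/\sqrt{c(n)}$, we get
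\begin{equation}\tag{5.6}
\frac{|\Omega(e_2)|}{|e_2|}=r^s\bigl(a(n)+O(r^2+r^{s'-s}\varepsilon)\bigr),\qquad
\frac{|\Omega(e_1)|}{|e_1|}=O(r^s\varepsilon+r^{s'}).
\end{equation}

\emph{Step 3: $a$ vanishes.} Suppose first that $s\ge1$. Then $|\Omega|=O(r)$, and $\Delta|\Omega|\ge-|\Omega|$ by (5.5) and Kato's inequality. The function $\rho/\sinh\rho$ is a positive solution of $\Delta g=-g$, and the ratio of $|\Omega|$ to it tends to zero. By the maximum principle $\Omega=0$, and (5.6) gives $a=0$.

Now let $s=1-\nu$ with $0<\nu<1$. Then $\phi_s=\phi^\vee-\mu-\nu\le-\nu$, so $\Delta|\Omega|\ge(\nu^2-1)|\Omega|$. A positive solution of the corresponding equation is
\[
g_\nu=\frac{\sinh\nu\rho}{\sinh\rho}=r^s\,\frac{1-r^{2\nu}}{1-r^2}.
\]
By (5.6), $|\Omega|/g_\nu$ has boundary values $a(n)$, so it is at most $\max a$. But $s'-s=m+2\nu$, so (5.6) also gives
\[
|\Omega|/g_\nu\ge a(n)(1+r^{2\nu})-o(r^{2\nu}).
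\]
Along a ray to a maximum point of $a$, these are compatible only if $\max a=0$.

\emph{Step 4: $\omega$ vanishes.} On each line $\epsilon\mapsto(z+\epsilon w,w)$, the function $\Psi$ is a polynomial of degree exactly $k$. So $\omega$ has a unique polynomial representative there of degree less than $k$. Since $a=0$, its degree is at most $k-2$. By the contour integral formula for interpolation, these polynomials form a smooth homogeneous function $\tilde\omega$ of frames. It differs from any local holomorphic extension of $\omega$ by $\Psi$ times a smooth function.

Put $\partial_1=w\cdot\partial_z$, so that $\partial_1^{k-1}\tilde\omega=0$ and $\db_1\tilde\omega=0$. The operators $\partial_1$ and $\db_2=z\cdot\partial_w$ commute with $\db_1$ and generate $\mathfrak{sl}_2$. Their commutator $[\db_2,\partial_1]$ acts on $\tilde\omega$ as $k-2+s$. Hence $\partial_1^k\db_2\tilde\omega=0$, and $\db_2\tilde\omega$ is a polynomial of degree less than $k$ on each line. It is divisible by $\Psi$, so it is zero. The $\mathfrak{sl}_2$ relations now give
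\[
0=\db_2^{\,k-1}\partial_1^{\,k-1}\tilde\omega=(k-1)!\;s(s+1)\cdots(s+k-2)\;\tilde\omega ,
\]
the product being empty for $k=1$. Thus $\tilde\omega=0$ and $\omega=0$.
\end{proof}

\section{The Correspondence Theorem}

\begin{proof}[Proof of the Theorem]
Propositions 2.9 and 3.8 show that $\X\mapsto\{\det X=0\}$ is a bijection from (ii) to (iii). By Lemma 5.1 and Propositions 5.2 and 5.4, taking the spectral curve maps (i) to (iii). This map is onto: a curve in (iii) comes from Nahm data, and by Theorem 4.3 and Proposition 4.7 these produce a monopole of mass $m$ and charge $k$ with that spectral curve.

Suppose that two monopoles of mass $m$ have the same curve. Since $f$ is unique up to a constant, Proposition 5.2 shows that their twistor bundles are isomorphic. So there is a parallel complex isomorphism which intertwines their Higgs fields. The unitary factor in its polar decomposition has the same properties. Its determinant is constant, so after multiplication by a phase it is an SU(2) gauge transformation.
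\end{proof}

\begin{proof}[Proof of the Corollary]
(1) Let $t$ and $t+1$ lie in $I$. By Lemma 2.3(2), $\ker\X(t)\cong H^0(F_{t+1}(-1,0))=0$. Define a pencil $\mathbb Y$ by $\check{\mathbb Y}=\X(t)^{-1}$, so that $Y(z,w)=\hat z^*\X^{-1}\hat w$. Consider the sheaf
\[
(\C^2\otimes\cO^k)\big/\bigl(\hat w\otimes\cO^k+\X(z\otimes\cO^k)\bigr).
\]
Contraction with $w^*$ identifies it with $F_t(0,1)$. Applying $\X^{-1}$ and contracting with $\hat z^*$ identifies it with the sheaf of $\mathbb Y$ twisted by $\cO(1,0)$. So $\mathbb Y$ presents $F_t(-1,1)=F_{t+1}$, and it is congruent to $\pm\X(t+1)$.

To find the sign, note that $Y(u)^{-1}=X(\hat u)-L^*GL$. Hence
\[
\operatorname{tr}\bigl(G\,Y(u)^{-1}\bigr)=\partial_\epsilon\partial_{\bar\epsilon}\log\det X(u+\epsilon\hat u)|_{\epsilon=0},
\]
which is at least $k$ at a minimum of $\det X$ on the unit sphere. So the sign is $+$, and $\X(t)$ is positive definite. After congruences we may write
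\[
\X(t)=\begin{pmatrix}1&B_t\\ B_t^*&B_t^*B_t+W_t^*W_t\end{pmatrix},
\]
and the relation just proved becomes
\begin{equation}\tag{6.1}
B_{t+1}W_t=W_tB_t,\qquad [B_{t+1},B_{t+1}^*]+W_tW_t^*-W_{t+1}^*W_{t+1}=0
\end{equation}
for $t+1\le T-1$. These are the Braam--Austin equations. If $m$ is an integer, the $m$ times $1-T,\dots,T-1$ form their lattice, and the condition (1.3) at $T-1$ is their boundary condition $\operatorname{rank}W_{T-1}=1$.

(2) In the coordinates $\zeta,\eta$ of Section 4, consider the union of $k$ curves (cf.\ [MNS])
\begin{equation}\tag{6.2}
\eta=-e^{i\theta_j}\zeta,\qquad \theta_j=\frac{2\pi j}{k+m},\qquad j=-\frac{k-1}2,\dots,\frac{k-1}2 .
\end{equation}
It is real, and it misses the diagonal because $|\theta_j|<\pi$. Its components meet only at $(0,0)$ and $(\infty,\infty)$. On the complements of these two points, write a section of $\cO_S(a,b)$ with principal powers as
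\[
z_1^{a+b}(\bar w_2/z_1)^b\,h_0(\zeta,\eta)=z_2^{a+b}(-\bar w_1/z_2)^b\,h_1(1/\zeta,1/\eta).
\]
On the $j$th component the two bases are positive multiples of $1+e^{-i\theta_j}|\zeta|^2$ and $1+e^{i\theta_j}|\zeta|^{-2}$. So $h_0=\zeta^{a+b}e^{ib\theta_j}h_1$ there. For $b=-a=k+m$ the transition factor is $(-1)^{k-1}$ on every component, which proves (b).

For $(a,b)=(k-2+s,-s)$, the function $h_0$ is a polynomial of degree at most $k-2$ on each component. Regard its coefficient of $\zeta^l$ as a function of $j$. The Taylor series at $(0,0)$ makes it a combination of the functions $e^{i\lambda\theta_j}$ with $\lambda=0,\dots,l$. The series at $(\infty,\infty)$ makes it a combination of those with $\lambda=-s,\dots,-s-(k-2-l)$. For $0<s<m+2$ these $k$ exponents are distinct modulo $k+m$. By the Vandermonde determinant the coefficient is zero. This proves (c), and the Theorem applies.
\end{proof}

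\begin{thebibliography}{MNS}
\bibitem[A]{A} Atiyah, M.F., \emph{Magnetic monopoles in hyperbolic spaces}, in Vector Bundles on Algebraic Varieties (Bombay, 1984), Oxford Univ. Press (1987), 1--33.
\bibitem[B]{B} Beilinson, A.A., \emph{Coherent sheaves on $\mathbb{P}^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978), 214--216.
\bibitem[BA]{BA} Braam, P.J., Austin, D.M., \emph{Boundary values of hyperbolic monopoles}, Nonlinearity 3 (1990), 809--823.
\bibitem[C]{C} Chakrabarti, A., \emph{Spherically and axially symmetric SU(n) instanton chains with monopole limits}, Nucl. Phys. B 248 (1984), 209--252.
\bibitem[H1]{H1} Hitchin, N.J., \emph{Monopoles and geodesics}, Comm. Math. Phys. 83 (1982), 579--602.
\bibitem[H2]{H2} Hitchin, N.J., \emph{On the construction of monopoles}, Comm. Math. Phys. 89 (1983), 145--190.
\bibitem[JN]{JN} Jarvis, S., Norbury, P., \emph{Compactification of hyperbolic monopoles}, Nonlinearity 10 (1997), 1073--1092.
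\bibitem[JT]{JT} Jaffe, A., Taubes, C., \emph{Vortices and Monopoles}, Birkh\"auser (1980).
\bibitem[MNS]{MNS} Murray, M.K., Norbury, P., Singer, M.A., \emph{Hyperbolic monopoles and holomorphic spheres}, Ann. Global Anal. Geom. 23 (2003), 101--128; arXiv:math/0111202.
\bibitem[MS1]{MS1} Murray, M.K., Singer, M.A., \emph{Spectral curves of non-integral hyperbolic monopoles}, Nonlinearity 9 (1996), 973--997.
\bibitem[MS2]{MS2} Murray, M.K., Singer, M.A., \emph{On the complete integrability of the discrete Nahm equations}, Comm. Math. Phys. 210 (2000), 497--519; arXiv:math-ph/9903017.
\bibitem[N]{N} Nahm, W., \emph{The construction of all self-dual multimonopoles by the ADHM method}, in Monopoles in Quantum Field Theory, World Scientific (1982), 87--94.
\bibitem[NR]{NR} Norbury, P., Rom\~ao, N.M., \emph{Spectral curves and the mass of hyperbolic monopoles}, Comm. Math. Phys. 270 (2007), 295--333; arXiv:math-ph/0512083.
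\bibitem[P]{P} Panagopoulos, H., \emph{Multimonopoles in arbitrary gauge groups and the complete SU(2) two-monopole system}, Phys. Rev. D 28 (1983), 380--384.
\bibitem[SS]{SS} Sibner, L.M., Sibner, R.J., \emph{Hyperbolic multi-monopoles with arbitrary mass}, arXiv:1210.0856 (2012).
\bibitem[Su]{Su} Sutcliffe, P., \emph{Hyperbolic monopole data}, arXiv:2507.14990 (2025).
\bibitem[Sy]{Sy} Symes, W.W., \emph{The QR algorithm and scattering for the finite nonperiodic Toda lattice}, Physica D 4 (1982), 275--280.
\bibitem[W]{W} Ward, R.S., \emph{Two integrable systems related to hyperbolic monopoles}, Asian J. Math. 3 (1999), 325--332; arXiv:solv-int/9811012.
\end{thebibliography}

\end{document}
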